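\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\rank}{\operatorname{rank}}

\title{Existence of least energy sign-changing solutions of the Yamabe
equation in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\footnotesize
\noindent{\bf Abstract.} We prove that for $n\ge40$ the equation
$-\Delta u=|u|^{4/(n-2)}u$ on $\R^n$ has a solution of least energy among all
its sign-changing solutions, with no symmetry constraint. The only obstruction
is that a minimizing sequence might split into positive and negative standard
bubbles. We show, in every dimension $n\ge3$, that such a splitting needs at
least seven bubbles. For $n\ge40$ we then produce a sign-changing solution with
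less energy than seven bubbles.\\
{\bf MSC 2020:} 35J61, 35B33, 35B44, 15B48.\\
{\bf Key words:} Yamabe equation, nodal solutions, critical points at infinity,
total positivity.\par}

\section{Introduction and main results}

Entire solutions of the Sobolev critical equation describe the loss of
compactness in conformal geometry and in many elliptic problems. They are also
the stationary states of the energy critical wave, heat and Schr\"odinger
equations; see for instance \cite{DKM}. We study them here without any sign
condition:
\begin{equation}\label{eq}
-\Delta u=|u|^{\frac4{n-2}}u,\qquad u\in D^{1,2}(\R^n),\quad n\ge3 .
\end{equation}
Stereographic projection identifies \eqref{eq} with the Yamabe equation on the
round sphere $S^n$. By \cite{CGS}, the positive solutions are the
\emph{bubbles}
\[
U_P(x)=c_n\Big(\frac{\lambda}{\lambda^2+|x-a|^2}\Big)^{\frac{n-2}2},\qquad
P=(a,\lambda)\in\R^n\times(0,\infty),
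\]
where $c_n=(n(n-2))^{(n-2)/4}$. We normalize the energy so that a bubble has
energy one:
\[
E(u)=\int_{\R^n}|u|^{2^*}\Big/\int_{\R^n}U_P^{2^*},\qquad 2^*=\frac{2n}{n-2}.
\]

Sign-changing, or \emph{nodal}, solutions were first found by Ding
\cite{Ding}, using symmetry. Del Pino, Musso, Pacard and Pistoia \cite{dPMPP}
built others by gluing many bubbles. The lowest nodal level is
\[
E_n=\inf\{E(u):\ u\text{ is a nodal solution of \eqref{eq}}\}.
\]
Weth \cite{Weth} proved that $E_n>2$. Clapp, Pistoia and Weth \cite{CPW} proved
that $E_3<18$, $E_4<14$, $E_5,E_6<12$, and $E_n<10$ for $n\ge7$. Symmetric
solutions with two nodal domains are natural candidates for the lowest level,
and their nondegeneracy has recently been studied by Neves and Pistoia
\cite{NP}.

However, as far as we know, it has not been decided in any dimension whether
$E_n$ is attained, that is, whether \eqref{eq} has a first excited state.
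Minimizing on the nodal Nehari set does not help, since that infimum equals $2$
and is not attained. One has to work with sequences of exact solutions, which
may break up into bubbles of both signs. The interactions between such bubbles
have both signs and may cancel.

To describe the cancellation, let $s>0$ and $k\ge2$. We say that distinct points
$a_1,\dots,a_k$ of a Euclidean space, with charges
$q_1,\dots,q_k\in\R\setminus\{0\}$, form a \emph{balanced configuration of
exponent $s$} if, for every $i$,
\begin{equation}\label{bal}
\sum_{j\ne i}\frac{q_j}{|a_i-a_j|^{s}}=0,\qquad
\sum_{j\ne i}\frac{q_j\,(a_j-a_i)}{|a_i-a_j|^{s+2}}=0 .
\end{equation}
For $s=1$ this system underlies a conjecture of Bahri and Xu \cite{BX} on
sign-changing critical points at infinity. They verified their conjecture for
three points. Chen, Ge, Jia and Lu \cite{CGJL} proved it for collinear points
and for up to five points. We shall exclude \eqref{bal} for up to six points and
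for every exponent. Reaching six is essential here, because our upper bound for
$E_n$ lies between $6$ and $7$.

Our main result is the following.

\begin{thm}\label{A}
Let $n\ge40$. Then $E_n<7$, and \eqref{eq} has a nodal solution of energy $E_n$.
The set of these solutions is compact in $D^{1,2}(\R^n)$ up to translations and
dilations. Moreover, $\limsup_{n\to\infty}E_n<6.45$.
\end{thm}

The compactness part of the argument works in all dimensions.

\begin{thm}\label{B}
Let $n\ge3$.
\begin{itemize}
\item[(i)] If $c<\min\{E_n+1,7\}$, the set of nodal solutions with $E(u)\le c$
is compact in $D^{1,2}(\R^n)$ up to translations and dilations.
\item[(ii)] If $E_n$ is not attained, then $E_n$ is an integer and $E_n\ge7$.
\end{itemize}
\end{thm}

We do not settle the existence question for $3\le n\le39$. In these dimensions,
Theorem \ref{B} and \cite{CPW} leave only finitely many values of $E_n$ for
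which existence could fail. For $7\le n\le39$ they are $7$, $8$ and $9$.

Section 2 collects the known results that we use. In Section 3 we show that
solutions cannot approach a critical point at infinity made of two to six
bubbles. The two theorems are proved in Section 4. The test function
computations are in the appendix.

\section{Preliminary results}

We write $\mu=\frac{n-2}2$, $p=\frac{n+2}{n-2}$ and $f(t)=|t|^{p-1}t$. The norm
of $L^r(\R^n)$ is $\|\cdot\|_r$, and $G$ is the fundamental solution of
$-\Delta$.

By elliptic regularity \cite{BK} and the Kelvin transform, a solution of
\eqref{eq} is of class $C^2$, is $O(|x|^{2-n})$ at infinity, and satisfies
$u=G*f(u)$. By the standard small energy estimate, solutions that tend to zero
in $L^{2^*}$ on an open set tend to zero locally uniformly there. Testing
\eqref{eq} with $u^\pm$ and using the sharp Sobolev inequality gives
$E(u)\ge2$ for nodal solutions. All other nonzero solutions are of the form
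$\pm U_P$.

We regard $P=(a,\lambda)$ as a point of hyperbolic space $\mathbb H^{n+1}$,
whose distance is given by
\begin{equation}\label{hyp}
\cosh d(P,P')=\frac{\lambda^2+\lambda'^2+|a-a'|^2}{2\lambda\lambda'} .
\end{equation}
A M\"obius map $g$ acts on functions by $u\mapsto|\det g'|^{1/2^*}u\circ g$.
This action preserves \eqref{eq} and the $L^{2^*}$ norm. It sends $U_P$ to
$U_{g^{-1}P}$, where $g$ is extended to an isometry of $\mathbb H^{n+1}$.

We use the bubble decomposition in the following form; see \cite{Struwe} and
\cite{Gerard}.

\begin{prop}\label{dec}
Let $(u_m)$ be nonzero solutions of \eqref{eq} with bounded energy. After passing
to a subsequence, there are $k\ge1$, nonzero solutions $W_1,\dots,W_k$, and
points $(a_{i,m},\lambda_{i,m})\in\mathbb H^{n+1}$, $1\le i\le k$, whose mutual
distances tend to infinity, such that
\[
\Big\|u_m-\sum_{i=1}^k\lambda_{i,m}^{-\mu}
W_i\Big(\frac{\cdot-a_{i,m}}{\lambda_{i,m}}\Big)\Big\|_{2^*}\to0,
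\qquad E(u_m)\to\sum_{i=1}^kE(W_i).
\]
\end{prop}

We call a sequence of solutions a \emph{$k$-bubble sequence} if
\begin{equation}\label{kb}
u_m=\sum_{i=1}^k\sigma_iU_{P_{i,m}}+w_m,\qquad \|w_m\|_{2^*}\to0,
\end{equation}
where $\sigma_i=\pm1$ and $d(P_{i,m},P_{j,m})\to\infty$ for $i\ne j$.

On the boundary of any ball $B_\varrho$ of radius $\varrho$, with outer normal
$\nu$, a solution satisfies the Pohozaev identities
\begin{align}
\int_{\partial B_\varrho}\Big(\mu u\,\partial_\nu u+\varrho(\partial_\nu u)^2
-\frac\varrho2|\nabla u|^2+\frac{\varrho}{2^*}|u|^{2^*}\Big)&=0,\label{P1}\\
\int_{\partial B_\varrho}\Big(\partial_\nu u\,\nabla u-\frac12|\nabla u|^2\nu
+\frac1{2^*}|u|^{2^*}\nu\Big)&=0.\label{P2}
\end{align}

Finally we need two classical facts about matrices. A square matrix is
\emph{strictly sign regular} if, for each $l$, its minors of order $l$ are
nonzero and have the same sign. Multiplication on either side by a positive
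diagonal matrix preserves this property.

\begin{prop}[\cite{GK}, \cite{Karlin}]\label{TP}
\begin{itemize}
\item[(i)] All eigenvalues of a strictly sign regular matrix are simple.
\item[(ii)] If $\kappa>0$, $0<X_1<\dots<X_l$ and $0<Y_1<\dots<Y_l$, then
$\det\big((X_i+Y_j)^{-\kappa}\big)>0$.
\end{itemize}
\end{prop}

Part (i) follows from Perron's theorem applied to the exterior powers. Part (ii)
follows from the Cauchy--Binet formula and the identity
$\Gamma(\kappa)(X+Y)^{-\kappa}=\int_0^\infty e^{-rX}e^{-rY}r^{\kappa-1}dr$.

\section{Critical points at infinity with at most six bubbles}

The aim of this section is the following result.

\begin{thm}\label{C}
If $n\ge3$ and $2\le k\le6$, then \eqref{eq} has no $k$-bubble sequence.
\end{thm}

It rests on two propositions, one analytic and one algebraic.

\begin{prop}\label{blow}
If \eqref{eq} has a $k$-bubble sequence with $k\ge2$, then $\R^n$ contains a
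balanced configuration of exponent $n-2$ with $k'$ points, where $2\le k'\le k$.
\end{prop}

\begin{prop}\label{alg}
For every $s>0$ and in every Euclidean space, a balanced configuration of
exponent $s$ has at least seven points.
\end{prop}

\begin{proof}[\bf Proof of Theorem \ref{C}]
By Proposition \ref{blow}, such a sequence would give a balanced configuration
with at most six points. This contradicts Proposition \ref{alg}.
\end{proof}

Deriving balancing conditions from Pohozaev identities is classical for positive
solutions; see for instance \cite{Li}. Here we must also allow towers and
clusters of bubbles. We deal with all of them by one choice of conformal frame.
The use of norms below $L^{2^*}$ in Step 2 is in the spirit of Devillanova and
Solimini \cite{DS}.

\begin{proof}[\bf Proof of Proposition \ref{blow}]
We omit the index $m$, write $U_i=U_{P_i}$, and pass to subsequences freely.

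\medskip
\noindent\underline{Step 1}: \emph{choice of frame.} Relabel so that
$d(P_1,P_2)=2L$ is the smallest of the mutual distances. Then $L\to\infty$.
Apply a M\"obius map so that the midpoint of $P_1$ and $P_2$ is $O=(0,1)$. We
have $d(O,P_1)=L$, and for $i\ne1$,
\[
d(O,P_i)\ge d(P_1,P_i)-L\ge L .
\]
Hence each $P_i$ converges to a point $a_i$ of the ideal boundary. After one more
M\"obius map fixing $O$, all the $a_i$ lie in $\R^n$.

Put $\varepsilon=e^{-L}$. By \eqref{hyp}, the scale of $U_i$ is
$\lambda_i=(1+|a_i|^2+o(1))e^{-d(O,P_i)}$. Therefore
\[
\lambda_i/\varepsilon\to\Lambda_i\in[0,\infty),\qquad \Lambda_1,\Lambda_2>0 .
\]
Let $I=\{i:\Lambda_i>0\}$. For distinct $i,j\in I$ we have
$\cosh d(P_i,P_j)\ge\frac12\varepsilon^{-2}$, so \eqref{hyp} gives
$|a_i-a_j|^2\ge\Lambda_i\Lambda_j$. Thus the points $a_i$, $i\in I$, are
distinct.

\medskip
\noindent\underline{Step 2}: \emph{an $L^1$ estimate.} We claim that
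\begin{equation}\label{L1}
\Big\|f(u)-\sum_{i=1}^k\sigma_iU_i^p\Big\|_1=o(\varepsilon^\mu).
\end{equation}
Let $r=\frac{n+1}{n-2}$ and $\frac1t=\frac1r+\frac2n$. Then $r<p<2^*$ and $t>1$.
Also $u\in L^r$, by its decay. At each point either $|u|\le2\sum_iU_i$ or
$|u|\le2|w|$. Hence
\[
|u|^p\le C\sum_iU_i^p+C|w|^{p-1}|u| .
\]
The Hardy--Littlewood--Sobolev and H\"older inequalities now give
\[
\|u\|_r\le C\|f(u)\|_t
\le C\sum_i\lambda_i^{\frac nr-\mu}+C\|w\|_{2^*}^{p-1}\|u\|_r .
\]
The last term can be absorbed. Since $\frac nr>\mu$ and
$\lambda_i\le C\varepsilon$, the norms $\|u\|_r$, $\|U_i\|_r$ and $\|w\|_r$ are
all $O(\varepsilon^{n/r-\mu})$.

Set $Z=|w|+\sum_{i\ne j}\min(U_i,U_j)$. Then
$\|Z\|_r=O(\varepsilon^{n/r-\mu})$. Moreover $\|Z\|_{2^*}\to0$, because
$\int U_i^pU_j\to0$ for $i\ne j$. Interpolation yields
\[
\|Z\|_p=o(\varepsilon^{n/p-\mu})=o(\varepsilon^{\mu/p}).
\]
We also have $\|U_i\|_p=O(\varepsilon^{\mu/p})$ and the pointwise bound
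\[
\Big|f(u)-\sum_i\sigma_iU_i^p\Big|\le C\Big(Z+\sum_iU_i\Big)^{p-1}Z .
\]
H\"older's inequality proves \eqref{L1}.

\medskip
\noindent\underline{Step 3}: \emph{the limit.} Let
$\Omega=\R^n\setminus\{a_1,\dots,a_k\}$. Convolving with $G$ and using
\eqref{L1}, we find that $\varepsilon^{-\mu}(u-\sum_i\sigma_iU_i)\to0$ in
$L^1_{\rm loc}(\R^n)$. Consequently $v=\varepsilon^{-\mu}u$ converges in
$L^1_{\rm loc}(\Omega)$ to
\[
\varphi(x)=\sum_{i\in I}q_i|x-a_i|^{2-n},\qquad
q_i=c_n\sigma_i\Lambda_i^\mu\ne0 .
\]
By \eqref{kb}, $u\to0$ in $L^{2^*}_{\rm loc}(\Omega)$, hence locally uniformly in
$\Omega$. Since $-\Delta v=|u|^{p-1}v$, linear elliptic estimates show that
$v\to\varphi$ in $C^1_{\rm loc}(\Omega)$.

Fix $i\in I$ and write $\varphi=q_i|x-a_i|^{2-n}+h_i$, where $h_i$ is harmonic
near $a_i$. Apply \eqref{P1} and \eqref{P2} on a small fixed ball
$B_\varrho(a_i)$, and divide by $\varepsilon^{2\mu}$. The terms containing
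$|u|^{2^*}$ become $O(\varepsilon^2)$. So $\varphi$ satisfies both identities
with these terms removed. In each of them the part that is quadratic in $q_i$
vanishes. Letting $\varrho\to0$ in the remaining parts gives
\[
-\frac{(n-2)^2}{2}|S^{n-1}|\,q_i\,h_i(a_i)=0,\qquad
-(n-2)|S^{n-1}|\,q_i\nabla h_i(a_i)=0 .
\]
These are the equations \eqref{bal} for $(a_i,q_i)_{i\in I}$ with $s=n-2$.
\end{proof}

For Proposition \ref{alg} we need two lemmas. The first will handle
configurations that do not lie on a circle or a line.

\begin{lem}\label{rank}
Let $k\ge4$ and $\kappa>0$. Let $B$ be a real symmetric $k\times k$ matrix with
positive off-diagonal entries. Define $D$ by $D_{ij}=B_{ij}^{-\kappa}$ for
$i\ne j$ and $D_{ii}=0$. If $\rank B\le2$, then
\[
\dim\ker D<\rank B .
\]
\end{lem}

\begin{proof}
If $\rank B=1$, then $D_{ij}=d_id_j$ for $i\ne j$, with all $d_i>0$. So $D$ is
congruent to the matrix $(1-\delta_{ij})$, which is invertible.

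Let $\rank B=2$. Write $B_{ij}=\beta(b_i,b_j)$, where $\beta$ is a nondegenerate
symmetric bilinear form on $\R^2$ and the $b_i$ span $\R^2$. The origin is not in
the convex hull of the $b_i$. Otherwise a convex combination of at most three of
them would vanish, although its product with a fourth one is positive. Hence
some linear form is positive on all the $b_i$.

Multiplying the $b_i$ by positive numbers replaces $D$ by a congruent matrix. So,
in a suitable basis and after relabelling, we may assume that
\[
b_i=(1,t_i),\qquad t_1\le\dots\le t_k .
\]
Let $\tau_1<\dots<\tau_N$ be the distinct values of the $t_i$, with
multiplicities $n_1,\dots,n_N$. The function $g(x,y)=\beta((1,x),(1,y))$ is
affine in each variable, and
\begin{equation}\label{two}
g(x,y)g(x',y')-g(x,y')g(x',y)=(x'-x)(y'-y)\det\beta .
\end{equation}

We have $g(\tau_\alpha,\tau_{\alpha'})>0$ for $\alpha\ne\alpha'$. We also have
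$g(\tau_\alpha,\tau_\alpha)>0$ if $n_\alpha\ge2$. The same holds if
$1<\alpha<N$, since $g(\tau_\alpha,\cdot)$ is then positive at $\tau_1$ and at
$\tau_N$. Call a position $(\alpha,\alpha')$ \emph{exceptional} if
$g(\tau_\alpha,\tau_{\alpha'})\le0$. Only $(1,1)$ and $(N,N)$ can be exceptional,
and only when the corresponding multiplicity is one. In particular
$g(t_2,t_2)>0$. So if there is an exceptional position, then $\beta$ is
indefinite and $\det\beta<0$.

Define an $N\times N$ matrix $K$ by
$K_{\alpha\alpha'}=g(\tau_\alpha,\tau_{\alpha'})^{-\kappa}$, except that we put a
large number $T$ in each exceptional position. We claim that $K$ is strictly sign
regular.

Consider first a minor of order $l$ that contains no exceptional position. Let
its rows correspond to $x_1<\dots<x_l$ and its columns to $y_1<\dots<y_l$. Choose
$y_-<y_1$ and $y_+>y_l$ so that $g(x_i,y_\pm)>0$ for all $i$. Then
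\[
g(x_i,y_j)=g(x_i,y_-)\,\frac{y_j-y_-}{y_+-y_-}\,(X_i+Y_j),
\]
where
\[
X_i=\frac{g(x_i,y_+)}{g(x_i,y_-)}>0,\qquad Y_j=\frac{y_+-y_j}{y_j-y_-}>0 .
\]
The $Y_j$ are strictly decreasing. By \eqref{two}, the $X_i$ are strictly
decreasing if $\det\beta<0$, and strictly increasing if $\det\beta>0$. By
Proposition \ref{TP}(ii), the minor is positive in the first case and has sign
$(-1)^{l(l-1)/2}$ in the second.

If a minor contains exceptional positions, they are at its upper left or lower
right corner, and $\det\beta<0$. The minor is a polynomial in $T$. Its leading
coefficient is either $1$ or a minor without exceptional positions, so it is
positive. The claim follows for large $T$.

Now define $\alpha(i)$ by $t_i=\tau_{\alpha(i)}$. For all $i,j$,
\[
D_{ij}=K_{\alpha(i)\alpha(j)}-K_{\alpha(i)\alpha(i)}\delta_{ij}.
\]
If $Dc=0$, then $K_{\alpha(i)\alpha(i)}c_i=\sum_jK_{\alpha(i)\alpha(j)}c_j$. So
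$c_i$ depends only on $\alpha(i)$, and the resulting vector of $\R^N$ is fixed by
\[
\operatorname{diag}(K_{\alpha\alpha})^{-1}\,K\,\operatorname{diag}(n_\alpha).
\]
This matrix is strictly sign regular. Proposition \ref{TP}(i) gives
$\dim\ker D\le1$.
\end{proof}

The second lemma concerns Pfaffians that arise in the inverse problem for
collinear central configurations. Their positivity in these orders is known in
that context; see \cite{AM} and \cite{Fer}. We include a short proof.

\begin{lem}\label{pf}
Let $l\in\{2,4,6\}$ and $\gamma\ge1$. Let $a_1,\dots,a_l$ be distinct points,
listed in order, on a line or a circle. Then the skew-symmetric matrix with
entries $|a_i-a_j|^{-\gamma}$ for $i<j$ has positive Pfaffian.
\end{lem}

\begin{proof}
For a perfect matching $M$ of $\{1,\dots,l\}$, let $\ell(M)$ be the product of
the distances between matched points, and let ${\rm cr}(M)$ be the number of
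crossings. The Pfaffian equals $\sum_M(-1)^{{\rm cr}(M)}\ell(M)^{-\gamma}$. If
$M'$ and $M''$ are the two ways of uncrossing a crossing pair of $M$, Ptolemy's
theorem gives $\ell(M)=\ell(M')+\ell(M'')$. By convexity,
\begin{equation}\label{unc}
\ell(M)^{-\gamma}\le\tfrac14\big(\ell(M')^{-\gamma}+\ell(M'')^{-\gamma}\big).
\end{equation}
This settles $l=4$, and $l=2$ is trivial.

For $l=6$ there are $5$, $6$, $3$ and $1$ matchings with $0$, $1$, $2$ and $3$
crossings. Those with one crossing are the six rotations of $\{13,24,56\}$, whose
uncrossings are $\{12,34,56\}$ and $\{14,23,56\}$. When we sum \eqref{unc} over
the six rotations, each matching without crossings occurs at most three times on
the right. So the terms with at most one crossing have a positive sum. The only
other negative term comes from $\{14,25,36\}$. It is smaller in absolute value
than the term of its uncrossing $\{15,24,36\}$, which has two crossings.
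\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{alg}]
Suppose that \eqref{bal} holds with $k\le6$. The first equation excludes $k=2$.
Define symmetric matrices by
\[
D_{ij}=|a_i-a_j|^2,\qquad Q=\operatorname{diag}(q_i),\qquad
B_{ij}=|a_i-a_j|^{-s-2}\quad(i\ne j),
\]
and choose $B_{ii}$ so that $\sum_jB_{ij}q_j=0$. We have
\[
D_{jl}=|a_j-a_i|^2+2(a_j-a_i)\cdot(a_i-a_l)+|a_i-a_l|^2 .
\]
Multiply by $B_{ij}q_j$ and sum over $j$. The first two sums vanish by
\eqref{bal}, and the third by the choice of $B_{ii}$. Therefore
\begin{equation}\label{BQD}
BQD=0 .
\end{equation}

\noindent\underline{Case 1}: \emph{the points do not lie on one line or circle.}
Then some four of them do not. Let $e_1,e_2,e_3$ be the three products of
opposite distances of these four points. The corresponding principal minor of $D$
equals
\[
-(e_1+e_2+e_3)(-e_1+e_2+e_3)(e_1-e_2+e_3)(e_1+e_2-e_3).
\]
It is nonzero by the strict Ptolemy inequality, so $\rank D\ge4$. Since $Q$ is
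invertible, \eqref{BQD} gives
\[
\rank B\le\dim\ker D\le k-4\le2 .
\]
This contradicts Lemma \ref{rank} with $\kappa=2/(s+2)$.

\medskip
\noindent\underline{Case 2}: \emph{the points lie on a line or a circle.} List
them in order, and write $[v,w]=\det(v,w)$ for $v,w\in\R^2$. There are
$v_i\in\R^2$ such that $[v_i,v_j]=|a_i-a_j|$ for $i<j$. On a line take
$v_i=(1,t_i)$, where $t_i$ is the abscissa of $a_i$. On a circle of radius $R$
take $v_i=\sqrt{2R}\,(\cos\frac{\theta_i}2,\sin\frac{\theta_i}2)$, where
$\theta_i\in[0,2\pi)$ is the angle of $a_i$.

By \eqref{BQD}, for each $i$ the quadratic form
$w\mapsto\sum_jB_{ij}q_j[v_j,w]^2$ vanishes at $v_1,v_2,v_3$. These vectors are
pairwise independent, so the form is zero. Polarizing, we get
\[
\sum_jB_{ij}[v_i,v_j]\;q_j[v_j,w]=0\qquad\text{for all }w\in\R^2 .
\]
Hence the skew-symmetric matrix $S_{ij}=B_{ij}[v_i,v_j]$ has rank at most $k-2$.
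On the other hand, $S_{ij}=|a_i-a_j|^{-s-1}$ for $i<j$. Lemma \ref{pf} gives
$\rank S\ge2\lfloor k/2\rfloor\ge k-1$, a contradiction.
\end{proof}

\begin{cor}\label{cor}
Let $(u_m)$ be nodal solutions with $E(u_m)\to e<E_n+1$. Then either $e$ is an
integer and $e\ge7$, or a subsequence converges in $D^{1,2}(\R^n)$, after
translations and dilations, to a nodal solution of energy $e$.
\end{cor}

\begin{proof}
Apply Proposition \ref{dec}. Suppose first that $k\ge2$. If some $W_i$ were
nodal, we would have $e\ge E_n+1$. So every $W_i$ is a bubble up to sign. Thus
$(u_m)$ is a $k$-bubble sequence and $e=k$. Theorem \ref{C} gives $k\ge7$.

If $k=1$, the rescaled solutions converge to $W_1$ in $L^{2^*}$, and hence in
$D^{1,2}$ by the equation. Since $E(W_1)=e\ge2$, the limit is nodal.
\end{proof}

\section{Proof of Theorems \ref{A} and \ref{B}}

\begin{proof}[\bf Proof of Theorem \ref{B}]
Both parts follow from Corollary \ref{cor}. For (ii), apply it to a minimizing
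sequence.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{A}]
By Theorem \ref{B}, it suffices to prove the upper bounds for $E_n$. We use
Ding's symmetric setting \cite{Ding}. For nonzero $u\in H^1(S^n)$, let
\[
J(u)=\frac{\int_{S^n}\big(|\nabla u|^2+\mu(\mu+1)u^2\big)}
{\big(\int_{S^n}|u|^{2^*}\big)^{2/2^*}},\qquad
R(u)=\Big(\frac{J(u)}{J(1)}\Big)^{n/2}.
\]
After multiplication by a constant and stereographic projection, a critical point
$u$ of $J$ becomes a solution of \eqref{eq} with energy $R(u)$.

Let $H$ be the subspace of functions invariant under $O(2)\times O(n-1)$. All
orbits of this group have positive dimension, and $H$ embeds compactly in
$L^{2^*}(S^n)$ \cite{Ding}. So the even functional $J$ satisfies the
Palais--Smale condition on the unit sphere of $H$. By symmetric criticality, its
critical points there are critical in $H^1(S^n)$.

Let $J_1\le J_2$ be the first two Lusternik--Schnirelmann values, defined with the
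Krasnoselskii genus. The minimizers of $J$ are the multiples of bubbles, and the
only invariant ones are the constants. Thus $J_1=J(1)$, and there are just two
critical points at this level. Equality $J_1=J_2$ would force infinitely many, so
$J_2>J_1$. A critical point at level $J_2$ therefore gives a solution of energy
greater than one, which must be nodal.

Let $u_1,u_2\in H$ be nonzero with $u_1u_2=0$. The unit circle in their span has
genus two. By H\"older's inequality, $R\le R(u_1)+R(u_2)$ on this circle. Hence
\[
E_n\le R(u_1)+R(u_2).
\]
For $n\ge40$ we have $\mu\ge19$, and Proposition \ref{test} gives
\[
E_n\le e^{0.4624+1.5/\mu}+e^{1.58+1.53/\mu}<1.72+5.27<7 .
\]
As $n\to\infty$, the middle expression tends to $e^{0.4624}+e^{1.58}<6.45$.
\end{proof}

\appendix
\section{Appendix}

This appendix provides the two test functions used above.

\begin{prop}\label{test}
If $\mu\ge19$, there are nonzero $u_1,u_2\in H$ with $u_1u_2=0$ and
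\[
\log R(u_1)\le0.4624+\frac{1.5}{\mu},\qquad
\log R(u_2)\le1.58+\frac{1.53}{\mu}.
\]
\end{prop}

\begin{proof}
For $(x',x'')\in S^n\subset\R^2\times\R^{n-1}$ with $x''\ne0$, define $z\ge0$ by
$|x''|=(1+2z)^{-1}$. The metric $|x''|^{-2}g_{S^n}$ is the product metric of
$\mathbb H^2\times S^{n-2}$, and $1+2z$ is the hyperbolic cosine of the distance
to the origin of $\mathbb H^2$. The conformal Laplacian of this product is
$-\Delta+\mu(\mu-1)$. Let $u=(1+2z)^\mu v(z)$, where $v$ is $C^1$ and $v,v'$
decay exponentially. Then, with $\omega=4\pi|S^{n-2}|$,
\begin{align*}
\int_{S^n}\big(|\nabla u|^2+\mu(\mu+1)u^2\big)
&=\omega\int_0^\infty\big(z(1+z)v'^2+\mu(\mu-1)v^2\big)\,dz,\\
\int_{S^n}|u|^{2^*}&=\omega\int_0^\infty|v|^{2^*}dz .
\end{align*}
Also $|S^n|=\omega\int_0^\infty(1+2z)^{-n}dz=\omega/(4\mu+2)$.

Take $v(z)=\sqrt{\rho((4\mu+2)z)}$, where $\rho$ is a probability density on
$(0,\infty)$. Define
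\[
I_j=\int_{\{\rho>0\}}y^j\,\frac{\rho'(y)^2}{\rho(y)}\,dy,\qquad
\Phi(\alpha)=\log\int_0^\infty\rho^\alpha\,dy .
\]
Substitution gives the exact formula
\begin{equation}\label{R}
\log R(u)=(\mu+1)\log\Big(1+\frac{A}{\mu+1}\Big)-\mu\,\Phi\Big(1+\frac1\mu\Big),
\end{equation}
where
\[
A=I_1-2+\frac{2I_1+I_2}{4\mu}.
\]
Since $\Phi(1)=0$ and $\mu\ge19$, Taylor's formula yields
\begin{equation}\label{Tay}
-\mu\,\Phi\Big(1+\frac1\mu\Big)\le-\Phi'(1)-\frac1{2\mu}\min_{[1,20/19]}\Phi'' .
\end{equation}

\noindent\emph{The function $u_1$.} Take $\rho(y)=\frac43(1-y/3)_+^3$. Then
$I_1=2$ and $I_2=3$, so $A=\frac7{4\mu}$. Moreover
\[
\Phi(\alpha)=\alpha\log\tfrac43+\log3-\log(1+3\alpha).
\]
Thus $-\Phi'(1)=\frac34-\log\frac43<0.4624$, and
$\Phi''=9/(1+3\alpha)^2>\frac12$ on $[1,20/19]$. The first term of \eqref{R} is
at most $A$. Hence
\[
\log R(u_1)\le\frac7{4\mu}+0.4624-\frac1{4\mu}.
\]

\noindent\emph{The function $u_2$.} Take
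\[
\rho(y)=\frac{(y-3)_+^3}{6\theta^4}\,e^{-(y-3)/\theta},\qquad\theta=\frac52 .
\]
Clearly $u_1u_2=0$. For $j=0,1,2$, the integral
$\frac16\int_0^\infty x^j(3/x-1)^2x^3e^{-x}dx$ equals $\frac12$, $1$ and $5$
respectively. Putting $y=3+\theta x$, we find
\[
I_1=\frac{\frac32+\theta}{\theta^2}=0.64,\qquad
I_2=\frac{\frac92+6\theta+5\theta^2}{\theta^2}=8.12,\qquad
A=-1.36+\frac{2.35}\mu .
\]
In particular $A\le-1.236$. We use $\log(1+x)\le x-x^2/2$ for $-1<x\le0$, together
with $\mu+1\le\frac{20}{19}\mu$. The first term of \eqref{R} is then at most
\[
A-\frac{A^2}{2(\mu+1)}\le-1.36+\frac{2.35-0.72}{\mu}.
\]
Next,
\[
\Phi(\alpha)=(1-\alpha)\log\theta-\alpha\log6+\log\Gamma(1+3\alpha)
-(1+3\alpha)\log\alpha .
\]
Let $\psi=\Gamma'/\Gamma$, and let $\gamma_E$ be Euler's constant. From
$\psi(4)=\frac{11}6-\gamma_E$ we get
\[
-\Phi'(1)=\log15-\tfrac32+3\gamma_E<2.94 .
\]
From $\psi'(x)>1/x$ we get, on $[1,20/19]$,
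\[
\Phi''(\alpha)=9\psi'(1+3\alpha)-\frac3\alpha+\frac1{\alpha^2}
>\frac1{\alpha^2(1+3\alpha)}>\frac15 .
\]
By \eqref{R} and \eqref{Tay},
\[
\log R(u_2)\le2.94-1.36+\frac{2.35-0.72-0.1}{\mu}=1.58+\frac{1.53}\mu .\qedhere
\]
\end{proof}

\end{document}
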